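# Wente Tori for Every Smooth Elliptic Norm

Claude

*Autonomous unpublished manuscript*

## Abstract

For every smooth elliptic norm on $\mathbf R^3$, with no symmetry assumed, we construct infinitely many compact immersed tori of constant anisotropic mean curvature.

## 1. Introduction

H. Wente [W] disproved Hopf's Conjecture with an immersed torus of constant mean curvature in $\mathbf R^3$, and N. Kapouleas [K1, K2] went on to produce every higher genus. If area is replaced by the energy of a smooth elliptic norm, the two classical uniqueness theorems survive: a compact surface of constant mean curvature is a Wulff shape if it is embedded [HLMG] or has genus 0 [HL, KP]. Other compact examples have been scarce. F. Morgan [M] found a polyhedral one, of higher genus, for the crystalline hexagonal norm, and Y. Jikumaru and M. Koiso [JK] found singular ones for nonconvex integrands. I know of no earlier torus for a general smooth norm. Theorem 5.2 gives infinitely many for every smooth elliptic norm, so the analog of Hopf's Conjecture always fails in the lowest genus possible.

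Wente's construction rests on mirror planes and the sinh-Gordon equation, and a general norm has neither. The Delaunay pieces of [K1] and [M] carry a force, which a single cycle of them cannot balance. We use instead a symmetry that every norm has. Subtracting the Wulff shape from the surface turns the equation into one of prescribed Gauss curvature, which is unchanged by reflection through the origin. Near any point of the Wulff shape this equation is nearly $\det D^2h=1$, and that has an explicit periodic solution (Section 3). We perturb one period to a "cell" and join $N$ cells in a ring (Section 4). A ring that is critical for a certain action is smooth. For large $N$ the action approximates an energy of loops on the Wulff shape, and a minimax argument finds a critical ring near a closed geodesic (Section 5).

**1.1. Sources.** Passing to a parallel surface of constant Gauss curvature is the anisotropic form of a classical observation of Bonnet. Conical points of such surfaces in the Euclidean case are studied in [GHM]. The holomorphic description of solutions of $\det D^2h=1$ with singularities is that of [Ma]. The model of Section 3 corresponds to the many-lobed limit of Wente's tori, which Kapouleas used in [K2]. The index count in Lemma 2.3 is Hopf's, as in [KP]. Broken geodesics and the minimax are Birkhoff's [B].

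## 2. Norms and Fronts

Section 2 replaces the surface by a parallel front and introduces rescaled coordinates.

**2.1. Norms and mean curvature.** Let $\Phi$ be positive and $C^\infty$ on $\mathbf R^3-\{0\}$, positively homogeneous of degree 1, and *elliptic*: for each unit vector $\nu$, the restriction $A$ of $D^2\Phi(\nu)$ to $\nu^\perp$ is positive definite. We do not require $\Phi$ to be even. The map $\xi=\nabla\Phi$ carries $S^2$ onto the boundary of the Wulff shape $W$, and $d\xi=A\,d\nu$. An immersed surface $X$ with unit normal $\nu$ is stationary for $\int\Phi(\nu)$ minus volume exactly when

$$(1)\qquad \operatorname{trace}(d\xi\circ dX^{-1})=1 .$$

For example, $X=2\xi$ satisfies (1). Other nonzero constants are obtained by scaling.

Give $S^2$ the metric $(\det A)^{1/4}A$, which is the affine (Blaschke) metric of $\partial W$. For tangent vectors to $S^2$, length, $\exp$, parallel transport, and multiplication by $i$ refer to this metric.

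**2.2. Fronts.** A *front* is a map $(Z,\nu)$ from an oriented surface into $\mathbf R^3\times S^2$ with $\nu\cdot dZ=0$. In local coordinates $u^1,u^2$, with $\xi=\xi(\nu)$, put

$$\Omega=\nu\cdot(Z_1\times Z_2-\xi_1\times\xi_2)\,du^1\wedge du^2,\qquad \mathcal A=\int Z\cdot\left(\xi_1\times\xi_2-\tfrac13 Z_1\times Z_2\right)du^1du^2 .$$

A *solution* is a front that is an immersion into $\mathbf R^3\times S^2$ and has $\Omega=0$. We call $\mathcal A$ the *action*. For a variation of closed, piecewise $C^1$ fronts, Stokes's theorem gives

$$(1)\qquad \dot{\mathcal A}=-\int(\nu\cdot\dot Z)\,\Omega ,$$

because the other terms are determinants of three vectors in $\nu^\perp$.

For every norm, the reflection $(Z,\nu)\mapsto(-Z,\nu)$ preserves $\Omega$. A front is *symmetric* if this reflection is induced by an orientation-reversing involution of its domain.

**2.3. Lemma.** *Let $(Z,\nu)$ be a smooth symmetric solution on a torus. If $X=Z+\xi$ is not constant, then $X$ is an immersion satisfying 2.1(1).*

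*Proof.* Make $\nu^\perp$ a complex line using the inner product $A^{-1}$, and let $Y=\xi-Z$. Then $dX$ and $dY$ take values in this line. The conditions $d(\nu\cdot dZ)=0$ and $\Omega=0$ are the real and imaginary parts of $\overline{dY}\wedge dX=0$. Hence the injective map $(dX,\overline{dY})$ has a complex line as its image. This gives the torus a smooth complex structure for which $dX$ is complex linear.

In a holomorphic coordinate $w$, write $dX=\operatorname{Re}(\kappa\,\mathbf e\,dw)$, where $\kappa$ is a complex function and the real and imaginary parts of the smooth vector $\mathbf e$ span $\nu^\perp$. Since $dX$ is closed, $|\kappa_{\bar w}|\le C|\kappa|$. By the similarity principle [V], a function satisfying such an inequality either vanishes identically or has isolated zeros of positive index.

Now $dX$ is a nonzero section of a line bundle of degree $\pm2\deg\nu$, and $\deg\nu=0$ by symmetry. So $dX$ has no zeros, and $X$ is an immersion with normal $\nu$. For $D=d\xi\circ dX^{-1}$, the equation $\Omega=0$ reads $\det(I-D)=\det D$, which is 2.1(1).

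**2.4. Frames.** A *frame* is a point $n\in S^2$ with a nonzero tangent vector $v$. Given a frame and $\varepsilon>0$, define coordinates $(x,h,z)\in\mathbf C\times\mathbf R\times\mathbf C$ on $\{\nu\cdot n>0\}$ by

$$\nu\parallel n+\varepsilon xv,\qquad h=\frac{Z\cdot(n+\varepsilon xv)}{\varepsilon^2A(v,v)},\qquad z=\frac{Z\cdot v+i\,(Z\cdot iv)}{\varepsilon A(v,v)} .$$

Dots between complex numbers denote the real inner product. Fronts are the surfaces on which $\theta=dh-z\cdot dx$ vanishes, and the reflection is $(x,h,z)\mapsto(x,-h,-z)$.

Let $\phi(x)$ be $\Phi(n+\varepsilon xv)/\varepsilon^2A(v,v)$ minus its affine part at 0, so that $\phi=\frac12|x|^2+O(\varepsilon|x|^3)$. The linear map $Z\mapsto(z,\,h-x\cdot z)$ has determinant $(\varepsilon|v|)^{-4}$. Therefore on fronts $\Omega$ is a positive multiple of

$$\omega=dz_1\wedge dz_2-\det D^2\phi\;dx_1\wedge dx_2 ,$$

and for a variation with velocity $V$,

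$$(1)\qquad (\nu\cdot\dot Z)\,\Omega=\varepsilon^4|v|^4\,\theta(V)\,\omega .$$

The *flat case* $\varepsilon=0$ means $\phi=\frac12|x|^2$.

Take a second frame with $n'=\exp_n(\varepsilon v)$ and $v'$ the parallel transport of $e^\alpha v$, where $\alpha\in\mathbf C$. The change of coordinates is induced by a linear map of $(z,h-x\cdot z)$. Since $n'=n+\varepsilon v+O(\varepsilon^2)$, this map is smooth in $(\varepsilon,n,v,\alpha)$ down to $\varepsilon=0$, where it becomes

$$(2)\qquad (x,h,z)=(1+e^\alpha x',\ |e^\alpha|^2h',\ e^\alpha z').$$

**2.5. Support functions.** To reach all normals, let $S_\varepsilon$ be the round sphere of radius $1/\varepsilon$, and let $\zeta\in S_\varepsilon$ represent the direction of $\hat\zeta=\zeta_1v+\zeta_2\,iv+\zeta_3n$. A front parametrized by its normal is described by the function $H(\zeta)=Z\cdot\hat\zeta/\varepsilon A(v,v)$, extended homogeneously of degree 1. Thus $H(x,1/\varepsilon)=h(x)$, and affine functions $\ell$ of $x$ become linear functions of $\zeta$.

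Let $H_W$ correspond to $\phi$. Let $B(H)$ be the Hessian of $H$ in $\mathbf R^3$ restricted to the tangent planes of $S_\varepsilon$, and let $[\,\cdot\,,\cdot\,]$ be the symmetric bilinear form with $[B,B]=\det B$. The equation $\Omega=0$ becomes

$$\det B(H)=\det B(H_W).$$

For frames in a compact set, $B(H_W)$ is bounded and uniformly positive. We take $S_0$ to be the $x$-plane.

We use two standard facts about Minkowski's problem [N, S]. The integral $\int H_1[B(H_2),B(H_3)]$ over the sphere is symmetric in its three arguments. The smooth solutions of $[B(H_W),B(g)]=0$ on the whole sphere are the linear functions. By the first fact, the closed front with $H=H_W+\ell+g$ has action

$$(1)\qquad 2\operatorname{vol}W-\varepsilon^4|v|^4\int_{S_\varepsilon}\left(g\,[B(H_W),B(g)]+\tfrac13\,g\det B(g)\right).$$

## 3. The Flat Model

Section 3 constructs a periodic solution in the flat case and proves the positivity lemma (3.3) on which the gluing depends.

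**3.1. The model.** For $b>0$ let

$$\varphi(w)=\sum_{m\in\mathbf Z}\frac1{4\sin^2\frac12\big(w+m(\pi+ib)\big)} .$$

This is an even elliptic function of order 2, with periods $2\pi$ and $\pi+ib$. The quantity

$$4\varphi(\pi)=\sum_{m\text{ even}}\frac1{\cosh^2(mb/2)}-\sum_{m\text{ odd}}\frac1{\sinh^2(mb/2)}$$

tends to 1 as $b\to\infty$ and to $-\infty$ as $b\to0$. Fix $b$ with $\varphi(\pi)=0$. Since $\pi$ is a half period, this zero is double, and modulo periods it is the only one.

Let $w_0=(\pi+ib)/2$, and define $G$ by $G'(w)=\varphi(w-w_0)/2i$ and $G(0)=0$. Then $G$ is odd. Termwise integration shows that $G(w+2\pi)=G(w)$ and $G(w+\pi+ib)=G(w)+\frac12$. For $w=s+it$ in $\mathbf C/2\pi\mathbf Z$, away from the poles, put

$$x=G(w)+G(-\bar w),\qquad z=G(w)-G(-\bar w).$$

The first summand is holomorphic and the second antiholomorphic. It follows that $z\cdot dx$ is closed and that $dz_1\wedge dz_2=dx_1\wedge dx_2$.

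On the lines $s\in\pi\mathbf Z$ we have $z=0$, and on the circles $t\in b\mathbf Z$ the function $x$ is constant. So $z\cdot dx$ has a single-valued primitive $h$ vanishing on this whole grid. The result is a solution of the flat equation, immersed because $G'$ vanishes only at poles of $G(-\bar w)$. It has the following properties.

(a) The involution $w\mapsto-\bar w$ induces the reflection. The shift $w\mapsto w+\pi+ib$ induces $x\mapsto x+1$, with $h$ and $z$ unchanged.

(b) On $t=0$ we have $x=h=0$, $z_t=0$, and $x_t=iz_s$. The curve $z=2G(s)$ is closed and regular, so its components $z_1,z_2$ are linearly independent functions of $s$.

(c) The strip $0\le t\le b$ contains two poles, $w_0$ and $-\bar w_0$. Near $w_0$ we may use $x$ as a coordinate, with $|x|$ comparable to $|w-w_0|^{-1}$. Because $G'(-\bar w)$ vanishes there to second order, $z=x+\text{const}+O(|x|^{-3})$. Hence

$$h=\tfrac12|x|^2+\ell_0+g_0,\qquad \ell_0\text{ affine},\qquad D^kg_0=O(|x|^{-2-k}).$$

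We call the circles $t=0$ and $t=b$ the *edges* of the strip, and identify them by the shift. *Odd* means odd under $w\mapsto-\bar w$. Fix $R$ so large that the part $|x|\ge R$ of the strip consists of two small punctured disks about the poles.

**3.2. Nearby fronts.** Choose along the model a smooth field of Lagrangian planes $P_w$ in $(x,z)$-space, transverse to the model and invariant under both symmetries in 3.1(a). Require that $P_w=\{x'=0\}$ on the two disks $|x|\ge R$, and that along $t=0$,

$$(1)\qquad P_s=\{(x',z'):\ x'\in\mathbf Rz_s,\ z'\in i\mathbf Rz_s\}.$$

Such a field exists because the Lagrangian complements of a Lagrangian plane form an affine space. For $(x',z')\in P_w$ and $f\in\mathbf R$, consider the point

$$\big(x+x',\ \ h+z\cdot x'+\tfrac12z'\cdot x'+f,\ \ z+z'\big).$$

Under this map $\theta$ pulls back to $df-\eta$. Here $\eta$ is a combination of $ds$ and $dt$, equal to $z'\cdot dx-x'\cdot dz$ up to quadratic terms. By transversality, $(w,f,\eta)$ are coordinates near the model. We call them the *chart*.

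Each small function $f(w)$ determines a front by $\eta=df$, and the front is symmetric if $f$ is odd. On the disks $|x|\ge R$, the function $f$ is simply added to $h$. The linearization of the flat equation at the model is

$$(2)\qquad \dot\omega=\Delta\dot f\;ds\wedge dt,\qquad \dot f=\theta(V).$$

Indeed, where $x$ is a local coordinate, $\dot\omega=\operatorname{div}((D^2h)^{-1}\nabla\dot f)\,dx_1\wedge dx_2$, and $D^2h=dx\cdot dz$ is $|dw|^2$ times the Jacobian of $x$. This proves (2) on a dense set, hence everywhere.

**3.3. Lemma.** *Let $f$ be odd and harmonic on the strip minus the poles, and $C^2$ up to the edges. Suppose that $f=\mathrm{const}+a\cdot x+O(|x|^{-3/2})$ near $w_0$, for some $a\in\mathbf C$. Then, with $\partial_n$ the outward normal derivative,*

$$(1)\qquad \int_{\text{edges}}f\,\partial_nf\ \ge\ C^{-1}\int_{\text{edges}}(f-a\cdot z)^2 .$$

*In particular, $f=0$ if $f$ vanishes on the edges.*

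*Proof.* Work on the rectangle $0<s<\pi$, on whose sides $s=0,\pi$ odd functions vanish. By 3.1(c), $g=f-a\cdot z$ is harmonic across $w_0$, with $\nabla g(w_0)=0$. The harmonic function $a\cdot z$ has a simple pole and no logarithmic term. So the pole contributes nothing to Green's identity for $g$ and $a\cdot z$.

By 3.1(b), $\partial_n(a\cdot z)=0$ on the edges. Hence $\int(a\cdot z)\,\partial_ng=0$ over the edges, and

$$\int f\,\partial_nf=\int g\,\partial_ng=\iint|\nabla g|^2 .$$

The trace inequality gives (1). If $f$ vanishes on the edges, then so does $a\cdot z$. Thus $a=0$, and $f=g=0$.

## 4. Cells and Rings

Proposition 4.2 turns one period of the model into an exact solution for the given norm, with prescribed data on its edges. Lemmas 4.4 and 4.5 describe the action of a chain of such cells.

**4.1. Cells.** Fix a frame $(n,v)$, a small $\varepsilon\ge0$, and a small $\alpha\in\mathbf C$. Place the strip in the coordinates of this frame, and modify it in two ways.

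First, replace the disk $|x|>R$ about $w_0$ by the whole part of $S_\varepsilon$ outside $\{|x|\le R\}$. Call this a *lobe*. On it use the support function $H_W+\ell_0+g_0$, with $g_0$ cut off in $1/\varepsilon\le|x|\le2/\varepsilon$. Join this to the model by a cutoff in $R\le|x|\le2R$. Treat the other pole symmetrically.

Second, adjust the chart so that near $t=b$ it agrees, under the shift, with the chart near $t=0$ of the next frame $(n',v')$ of 2.4. The two charts differ by a contact transformation induced by a linear map near the identity. This is the time-one flow of a contact vector field commuting with the reflection. Multiply its contact Hamiltonian by a cutoff function of $t$, and use the resulting flow.

A *cell* is the front given by a small odd function $f$ in this modified chart. On the first lobe, $f$ is added to the support function.

We measure $f$ as follows. Let $r\ge1$ be a smooth weight, equal to 1 off the lobes, and comparable on them to the distance in $S_\varepsilon$ from $x=0$. Let $\chi$ be a cutoff on the first lobe, 0 for $|x|\le2R$ and 1 for $|x|\ge3R$. On the half $0\le s\le\pi$ write

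$$f=g+\chi\ell,\qquad \ell\text{ affine}.$$

For $\varepsilon>0$, make this splitting unique by requiring $g$ to be orthogonal to the linear functions on the hemisphere $\zeta_3<0$. The norm of $f$ is the size of the coefficients of $\ell$ plus the $C^{2,1/2}$ norm of $r^{3/2}g$, in the metric divided by $r^2$. The error in the equation is measured by the $C^{0,1/2}$ norm of $r^{7/2}$ times the error, in the same metric. On a lobe the error means $\det B(H)-\det B(H_W)$.

Along an edge where $f=y(s)$, the points

$$f=y,\qquad f_s=y_s,\qquad f_t=q$$

with $q$ varying form a front, which we call a *wall*. Attach to each edge of the cell the wall running from its actual value of $f_t$ to $q=0$. Write the action of the cell with these two walls as

$$4\operatorname{vol}W+\varepsilon^4|v|^4E_\varepsilon .$$

**4.2. Proposition** (Cells). *Let the frame range over a compact set. For all small $\varepsilon\ge0$ and $\alpha$, and all small odd $y,y^+\in C^{2,1/2}$, there is a unique small $f$, equal to $y$ on $t=0$ and to $y^+$ on $t=b$, whose cell is a solution.*

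*The number $E_\varepsilon$ and the edge values of $f_t$ in $C^{1,1/2}$ are smooth functions of $(n,v,\alpha,y,y^+)$. As $\varepsilon\to0$ they converge uniformly, with derivatives of every order, to their values for $\varepsilon=0$, which do not depend on $(n,v)$.*

*Proof of the linear estimate.* Linearize at $\alpha=0$, $f=0$. We claim that for small $\varepsilon$, the norm of $f$ is bounded by a fixed multiple of the norms of its image and its edge values.

Otherwise there are $\varepsilon_k\to0$, convergent frames, and $f_k=g_k+\chi\ell_k$ of norm 1 whose images and edge values tend to 0. A subsequence converges on compact sets to a function as in Lemma 3.3 that vanishes on the edges. Thus $\ell_k\to0$, and $g_k\to0$ on compact sets. By Schauder estimates, $r^{3/2}|g_k|$ stays away from 0 at some points of a lobe, where $r=r_k\to\infty$.

If $\varepsilon_kr_k\to0$, rescaling by $r_k$ gives a nonzero harmonic function on $\mathbf C-\{0\}$ bounded by $C|x|^{-3/2}$. Its Fourier expansion shows that this is impossible.

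Otherwise, rescaling to the unit sphere gives a nonzero solution $g$ of $[B(H_W),B(g)]=0$ on the sphere minus one point, bounded by $C\operatorname{dist}^{-3/2}$. Then $g$ is integrable, and the distribution $[B(H_W),B(g)]$ is a combination of a point mass and its first derivatives. By self-adjointness this distribution annihilates linear functions. Linear functions realize every 1-jet at the point, so the distribution vanishes. By 2.5, $g$ is linear, and by our normalization it is zero. This contradiction proves the claim.

For $\varepsilon>0$ we have an elliptic Dirichlet problem of index 0 on a compact surface, so the linearization is invertible, uniformly in $\varepsilon$. For $\varepsilon=0$, Lemma 3.3 gives injectivity. Cutting off the data and letting $\varepsilon\to0$ gives surjectivity with the same bound.

*Proof of existence.* In these norms, each derivative of the equation with respect to $f$ and $(n,v,\alpha)$ is bounded independently of $\varepsilon$. On the part $|x|\ge3R$ of a lobe this holds because the equation is quadratic in $B(g)$ and does not involve $\ell$.

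At $\alpha=0$, $f=0$, the error is $O(\varepsilon)$ on the part $|x|\le2R$. For $2R\le|x|\le1/\varepsilon$ it is

$$2[D^2\phi-I,\,D^2g_0]=O(\varepsilon r^{-3}).$$

Where $g_0$ is cut off it is $O(r^{-4})$, and beyond that it is 0. Its norm is therefore $O(\varepsilon^{1/2})$. The implicit function theorem gives $f$, smooth in the parameters, with each derivative bounded uniformly in $\varepsilon$.

*Proof of convergence.* On a lobe, a flat solution is $\frac12|x|^2$ plus an affine function plus a remainder $\tilde g=O(r^{-3/2})$. Since $\Delta\tilde g=-\det D^2\tilde g=O(r^{-7})$, in fact $\tilde g=O(r^{-2})$, with the corresponding bounds on derivatives. So the flat solution can be transplanted to $S_\varepsilon$ just as the model was, with error $O(\varepsilon^{1/2})$. By the linear estimate, the true solution with the same $(\alpha,y,y^+)$ differs from the transplant by $O(\varepsilon^{1/2})$.

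To compute the action of a lobe beyond $|x|=3R$, multiply its remainder by $\chi$. This closes it up to a front over all of $S_\varepsilon$. Apply 2.5(1), and subtract the action over the disk $|x|\le3R$. The integrand in 2.5(1) is $O(r^{-5})$, as are its derivatives in the parameters. All other contributions to $E_\varepsilon$ are integrals over fixed compact sets.

This expression makes sense for $\varepsilon=0$ and defines $E_0$. It shows that $E_\varepsilon\to E_0$ uniformly, with each derivative uniformly bounded. The same is true of the edge values of $f_t$. Interpolation along lines in the parameter space, after shrinking it slightly, gives convergence of the derivatives.

**4.3. Rings.** Let $\mathcal Y^k$ be the space of odd $C^{k,1/2}$ functions of $s$ that are $L^2$-orthogonal to the functions $z_1,z_2$ of 3.1(b). Let $\Pi$ be the orthogonal projection onto it.

A *ring* consists of points $n_j\in S^2$ and small functions $y_j\in\mathcal Y^2$, for $j\in\mathbf Z/N\mathbf Z$, such that

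$$n_{j+1}=\exp_{n_j}(\varepsilon v_j),\qquad v_{j+1}=\text{the parallel transport of }e^{\alpha_j}v_j,$$

with the frames in a fixed compact set and every $\alpha_j$ small. Proposition 4.2 gives a cell for each $(n_j,v_j,\alpha_j,y_j,y_{j+1})$. With their walls, these cells form a closed, symmetric, piecewise $C^1$ front on a torus. Its action is

$$(1)\qquad \mathcal A=4N\operatorname{vol}W+\varepsilon^4\sum_j|v_j|^4E_\varepsilon(n_j,v_j,\alpha_j,y_j,y_{j+1}).$$

At the $j$th edge, let $q^-$ and $q^+$ be the values of $f_t$ from cells $j-1$ and $j$. Both $dx_1\wedge dx_2$ and $dz_1\wedge dz_2$ vanish on the planes 3.2(1). Hence $\omega$ restricted to the wall does not involve $y_{ss}$:

$$\omega=\psi(s,y,y_s,q)\,ds\wedge dq .$$

By 3.2(2), $\psi$ is close to 1. Define the *jump*

$$J_j=\int_{q^+}^{q^-}\psi\,dq .$$

It is an odd $C^{1,1/2}$ function of $s$, and it vanishes only where $q^+=q^-$. Since the cells are solutions, 2.2(1) and 2.4(1) give

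$$(2)\qquad \dot{\mathcal A}=\varepsilon^4\sum_j|v_j|^4\iint_{q^+}^{q^-}\theta(V)\,\psi\,dq\,ds ,$$

each term being computed in its own frame.

If only $y_j$ varies, then $\theta(V)=\dot y_j$ on the $j$th wall. So the $y_j$-gradient of $\varepsilon^{-4}\mathcal A$ is $|v_j|^4\,\Pi J_j$.

Formula (2) also holds for finitely supported variations of an open chain of cells. After division by $\varepsilon^4$ it persists in the limit $\varepsilon=0$, by Proposition 4.2.

**4.4. Lemma.** *If $\varepsilon$ and the $\alpha_j$, $y_j$ are small enough, independently of $N$, then a ring that is critical for $\mathcal A$ is a smooth solution.*

*Proof.* Criticality in $y_j$ says that $J_j$ is a combination of $z_1$ and $z_2$. Now move $n_j$ alone, with velocity $\varepsilon av_j$, where $a\in\mathbf C$. Only frames $j-1$ and $j$ change.

By 2.4(2), up to $O(\varepsilon)$, frame $j-1$ moves by a similarity about $x=0$. Frame $j$ moves by such a similarity together with the translation of $x$ by $a$. For a similarity,

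$$\theta(V)=2(\operatorname{Re}\dot\alpha)\,h-z\cdot(\dot\alpha x),$$

which vanishes on the model edge, where $x=h=0$. For the translation, $\theta(V)=-a\cdot z$.

The walls are close to the model edge and $\psi>0$. So 4.3(2) gives

$$\Big|\int(a\cdot z)\,J_j\,ds\Big|\le\delta\,|a|\,\big(\|J_{j-1}\|_{L^1}+\|J_j\|_{L^1}\big),$$

with $\delta$ as small as we please. For a suitable unit $a$, the left side is at least $C^{-1}\|J_j\|_{L^1}$. Taking the maximum over $j$ shows that every $J_j=0$.

Thus $f$ is $C^1$ across the edges. The equation then matches $f_{tt}$, so $f$ is $C^{2,1/2}$, and it is smooth by elliptic regularity.

**4.5. Lemma.** *For an infinite flat chain with steps $v_j\in\mathbf C$, consider the formal sum*

$$\mathcal S=\sum_j|v_j|^4E_0\big(\log(v_{j+1}/v_j),\,y_j,\,y_{j+1}\big).$$

*Let $\mathcal H$ be the derivative of its gradient $(\partial_{v_j}\mathcal S,\ |v_j|^4\Pi J_j)$ at $v_j\equiv L>0$, $y_j\equiv0$. It is a convolution operator from sequences in $\mathbf C\times\mathcal Y^2$ to sequences in $\mathbf C\times\mathcal Y^1$.*

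*Then $\mathcal H$ has an inverse, given by convolution with an exponentially decaying kernel. The symbol $\hat{\mathcal H}(k)$ is positive definite for all real $k$, and $c=E_0(0,0,0)$ is positive.*

*Proof.* By scaling take $L=1$. Write $v_j=n_{j+1}-n_j$, and take a finitely supported variation $(\dot n,\dot y)$ of the model.

On each cell, $f=\theta(V)$ is harmonic by 3.2(2). It has the behavior at the poles required in Lemma 3.3. For the part of $f$ due to a change of frame, this follows from 3.1(c) and the formulas for $\theta(V)$ in 4.4, in which the quadratic terms cancel. On the $j$th edge, $f=\dot y_j-\dot n_j\cdot z$.

Differentiate 4.3(2) at the model, where all jumps vanish. The second variation is the sum over the cells of $\int_{\text{edges}}f\,\partial_nf$. Since $\dot y_j$ is orthogonal to $z_1$ and $z_2$, Lemma 3.3 bounds this below by

$$C^{-1}\sum_j\big(|\dot n_{j+1}-\dot n_j|^2+\|\dot y_j\|_{L^2}^2\big).$$

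By Plancherel's theorem, $\hat{\mathcal H}(k)\ge C^{-1}$ as a Hermitian form on $\mathbf C\times L^2$ for $k\notin2\pi\mathbf Z$. By continuity this holds for all real $k$.

The solution of the linearized cell problem is the ordinary harmonic extension of its edge values plus a smooth correction of finite rank. Hence the $y$-block of $\hat{\mathcal H}(k)$ is $2|\partial_s|$ plus a compact operator. So $\hat{\mathcal H}(k)$ is Fredholm of index 0, and therefore invertible. It is a trigonometric polynomial in $k$, so its inverse is analytic, with exponentially decaying Fourier coefficients.

Finally, the $v$-block of $\hat{\mathcal H}(0)$ is the Hessian of $c|v|^4$. Thus $c>0$.

## 5. Anisotropic Tori of Wente

Proposition 5.1 reduces the search for critical rings to a problem about polygons with a fixed number of vertices. Theorem 5.2 solves that problem by minimax.

For $p=(p_a)\in(S^2)^K$, with indices mod $K$, put

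$$\Theta(p)=K^3\sum_a\operatorname{dist}(p_a,p_{a+1})^4 .$$

When the sides are short, this is $\int_0^1|\gamma'|^4$ for the broken geodesic with $\gamma(a/K)=p_a$. The critical points with $\Theta>0$ are then the closed geodesics of constant speed.

**5.1. Proposition** (Reduction). *Fix $0<L_0<L_1$, and let $K$ be large. Let $\mathcal C\subset(S^2)^K$ be a compact set of closed geodesics with speeds in $[L_0,L_1]$. There are a neighborhood $U$ of $\mathcal C$ and, for all large multiples $N$ of $K$, smooth functions $\Theta_N$ on $U$ such that*

(i) *each critical point of $\Theta_N$ yields a critical ring with $\varepsilon=1/N$, as small as Lemma 4.4 requires;*

(ii) *$\Theta_N\to c\,\Theta$ in $C^1(U)$ as $N\to\infty$.*

*Construction of $\Theta_N$.* Fix $\gamma\in\mathcal C$, of speed $L$. Identify the tangent planes along $\gamma$ with $\mathbf C$ so that $\gamma'=L$. Write

$$n_j=\exp_{\gamma(j\varepsilon)}\sigma_j,\qquad u_j=(\sigma_{j+1}-\sigma_j)/\varepsilon .$$

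By 4.3(1),

$$\mathcal E:=\varepsilon^{-3}(\mathcal A-4N\operatorname{vol}W)=\varepsilon\sum_je_j(\sigma_j,u_j,u_{j+1},y_j,y_{j+1}).$$

By Proposition 4.2, $e_j$ differs by $o(1)$, together with its derivatives, from

$$|v|^4E_0\big(\log(v^+/v),\,y_j,\,y_{j+1}\big).$$

Here $v$ and $v^+$ are the velocities of the curves $\exp_\gamma\sigma$ with $\sigma=\sigma_j$ and $\sigma'=u_j$, $u_{j+1}$ respectively. In a radially parallel frame, $v=L+u_j+O(|\sigma_j|^2)$.

Put $P_j=\partial_{u_j}(e_{j-1}+e_j)$ and $S_j=\partial_\sigma e_j$. Then

$$\partial\mathcal E/\partial\sigma_j=P_{j-1}-P_j+\varepsilon S_j .$$

Let $M=N/K$, and prescribe $n_{aM}=p_a$ for $p$ near $\gamma$. This fixes the mean of $u$ on each block $aM\le j<(a+1)M$. The ring is critical in all remaining variables exactly when there are constants $\lambda_a\in\mathbf C$ such that, on the $a$th block,

$$(1)\qquad P_j-\varepsilon\sum_{aM<k\le j}S_k=\lambda_a,\qquad |v_j|^4\,\Pi J_j=0 .$$

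We solve (1) for $(u,y,\lambda)$ in the sup norm. When $p=\gamma$, $u=0$, $y=0$, and $\lambda_a=4cL^3$, the error is $o(1)$.

With $p$ fixed, $\sup|\dot\sigma|\le K^{-1}\sup|\dot u|$, and the sum in (1) has total weight at most $K^{-1}$. So the linearization of (1) differs by $O(K^{-1})+o(1)$ from

$$(2)\qquad (\dot u,\dot y,\dot\lambda)\mapsto\mathcal H(\dot u,\dot y)-(\dot\lambda,0),$$

where $\dot u$ has mean 0 on each block and $\dot\lambda$ is constant on each block.

To invert (2), apply $\mathcal H^{-1}$ and choose $\dot\lambda$ to make the block means of $\dot u$ vanish. By Lemma 4.5, the block means of the $u$-component of $\mathcal H^{-1}(\dot\lambda,0)$ are $D\dot\lambda_a$, up to an operator of norm $O(1/M)$ applied to $\dot\lambda$. Here $D$ is the positive definite $u$-block of $\hat{\mathcal H}(0)^{-1}$. So for large $M$, (2) has an inverse bounded independently of $K$ and $N$.

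All of these estimates hold equally in the mean norm $\varepsilon\sum_j\|\cdot\|$, because the kernel of $\mathcal H^{-1}$ decays exponentially.

Now fix $K$ large. The second derivatives of the left side of (1) are uniformly bounded. For $p$ near $\gamma$ and $N$ large, the implicit function theorem gives a solution, smooth in $p$ and unique in a ball of fixed radius. Its distance from the center is $O(K\operatorname{dist}(p,\gamma))+o(1)$.

By uniqueness, different nearby choices of $\gamma$ give the same ring. We thus obtain a ring for every $p$ in a small neighborhood $U$ of $\mathcal C$. Let $\Theta_N(p)$ be its value of $\mathcal E$. Statement (i) follows, since the ring is already critical in all the other variables.

*Proof of convergence.* Let $\bar u$ be obtained by sampling the broken geodesic through $p$. When $u_j=u_{j+1}$ and $y=0$, the limit of $e_j$ is $c|v|^4$, and the flat jumps vanish. The geodesic equation on each side therefore shows that $(\bar u,0)$ satisfies (1), for suitable $\lambda$, with the following error. It is bounded at the $O(K)$ indices next to a vertex, and it is $o(1)$ elsewhere. So the error tends to 0 in the mean norm.

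Between $(\bar u,0)$ and the true solution, the averaged linearization of (1) is a small perturbation of (2), also in the mean norm. Hence

$$\varepsilon\sum_j\big(|u_j-\bar u_j|+\|y_j\|\big)\to0,$$

uniformly in $p$. This gives $\Theta_N\to c\,\Theta$.

By (1), the derivative of $\Theta_N$ in a direction $\dot p$ is

$$\varepsilon\sum_j(P_j\cdot\dot u_j+S_j\cdot\dot\sigma_j)$$

for any variation of the $\sigma_j$ with the given values at the vertices. Use the sampled variation of the broken geodesic, for which $\dot u$ and $\dot\sigma$ are bounded. The sum converges uniformly to the first variation of $c\int|\gamma'|^4$. This proves (ii).

**5.2. Theorem** (Anisotropic tori of Wente). *For every smooth elliptic norm on $\mathbf R^3$, even or not, there are infinitely many noncongruent compact immersed tori of constant mean curvature 2.1(1).*

*More precisely, there is a $K$ such that for every large multiple $N$ of $K$ there is such a torus with $N$ lobes, close to the translates $2\,\partial W-\xi(n_j)$ with small caps removed. As $N\to\infty$ along a subsequence, the points $\xi(n_j)$ trace out a closed geodesic of the affine metric of $\partial W$.*

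*Proof.* Fix a smooth sweepout of $S^2$ by loops, beginning and ending with constant loops and of degree 1. Let all its speeds be less than $L_1$. Let $L_0$ be the injectivity radius, enlarging $L_1$ if necessary so that $L_0<L_1$. Take $K$ as in Proposition 5.1, and so large that $\Theta$ is smooth on $\{\Theta\le L_1^4\}$.

The inscribed $K$-gons form a path in $\{\Theta<L_1^4\}$ between constant polygons. Let $\mu$ be the infimum of $\max\Theta$ over all homotopic paths. Each such path contains a polygon of length at least $L_0$, for otherwise the sweepout would contract along geodesics to the first vertices. By Hölder's inequality,

$$L_0^4\le\mu<L_1^4 .$$

By the deformation lemma, $\mu$ is a critical value. The critical set $\mathcal C$ at this level is compact and consists of closed geodesics of speed $\mu^{1/4}$.

Apply Proposition 5.1, with $U\subset\{0<\Theta<L_1^4\}$. Let $\beta$ be a cutoff supported in $U$ and equal to 1 near $\mathcal C$, and put

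$$\tilde\Theta_N=\Theta+\beta\,(c^{-1}\Theta_N-\Theta).$$

Then $\tilde\Theta_N\to\Theta$ in $C^1$, and the two functions agree outside $U$. The same minimax gives critical points of $\tilde\Theta_N$ with values tending to $\mu$. These points approach $\mathcal C$. For large $N$ they lie where $\beta=1$, so they are critical for $\Theta_N$.

By Proposition 5.1(i) and Lemma 4.4, we obtain a smooth symmetric solution $(Z,\nu)$ on a torus. On the first lobe of cell $j$, outside any fixed neighborhood of $\nu=n_j$, the map $Z$ is $C^1$-close to $\xi-\xi(n_j)$. So $X=Z+\xi$ is close there to $2\xi-\xi(n_j)$, and in particular it is not constant. By Lemma 2.3, $X$ is an immersion of constant mean curvature.

The areas of these tori tend to infinity with $N$, so infinitely many are noncongruent. Since the critical points approach $\mathcal C$, the points $n_j$ subconverge to a geodesic in $\mathcal C$.

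*Remark.* Theorem 5.2 applies to every smooth elliptic approximation of the hexagonal norm of [M]. The required $N$ depends on the norm, and the proof does not treat crystalline norms themselves.
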